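\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\uo}{\underline{\omega}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}
\title{Divergent expansions in lattice QED: Non-analyticity of the vacuum energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study four-dimensional lattice qed in infinite volume, with massive Wilson fermions and a massless photon. We show that the vacuum energy density has an asymptotic expansion in the fine structure constant whose $n$-th coefficient is bounded by $C^n\sqrt{n!}$. If there are at least two species of fermions, we prove that for almost all values of their masses this bound is attained along a subsequence, up to a factor $(\log n)^{O(n)}$. Thus the perturbation series has radius of convergence zero, as Dyson argued in 1952, and it diverges at the rate predicted by semiclassical calculations. As a corollary, the vacuum energy is not analytic at zero charge.
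\end{abstract}

\section{Introduction}

The predictions of quantum electrodynamics (qed) are obtained from power series in the charge $g$, and it is a basic question whether these series converge. For an atom in non-relativistic qed, Hasler and Herbst \cite{HH11} proved that they do. At fixed ultraviolet cutoff the ground state and its energy are analytic in $g$, on a disc which does not shrink as the infrared cutoff is removed. In that model the number of electrons is fixed. When pairs can be created, Dyson \cite{D52} argued for the opposite conclusion. For $g^2<0$ like charges attract, the vacuum is unstable against the formation of large clouds of electrons and of positrons, and so the series should diverge for every $g\neq0$. Semiclassical calculations which take the Pauli principle into account \cite{IPZ77,BIZP78,BF78} predict that this instability makes the coefficient of $g^{2n}$ grow like $C^n\Gamma(n/2)$.

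In this paper we prove divergence, with this exponent, for non-compact Euclidean lattice qed in four dimensions. As in \cite{HH11}, the ultraviolet cutoff is fixed and the infrared cutoff is removed. Our main result is Theorem \ref{thm:main}. It states that the coefficients of the vacuum energy density are infrared finite, that they are bounded by $(C\sqrt n)^n$, and that they form an asymptotic expansion. It further states that, for two or more species of fermions and Lebesgue almost all positive masses, infinitely many coefficients exceed $(\sqrt n/(\log n)^q)^n$ in absolute value, for some $q$. The masses need not be large. The divergence is a collective effect of long wavelength photons. If the photon has a mass $\sigma>0$, then the series converges for $|g|<{\rm const}\cdot\sigma$, uniformly in the volume, see Theorem \ref{thm:massive}.

Divergence of perturbation theory has been proven for scalar fields in two and three dimensions \cite{J65,CR82}. These proofs bound sums of Feynman graphs from below, using control of their signs. In qed there are large cancellations between graphs, due both to Fermi statistics and to gauge invariance, and to our knowledge Dyson's mechanism has not been established rigorously before. We refer to \cite{HRS17} for a review, and to \cite{ZV26}, where the nature of the series is described as an open problem and bounds on the energy of a Hamiltonian lattice model are derived. The closest constructive result is due to Dimock and Hurd \cite{DH92}, who controlled the infrared behavior of qed with an ultraviolet cutoff and heavy fermions. Convergent expansions for lattice fermions coupled to a massive vector field are known, see \cite{FMR26} and references therein. In statistical mechanics, the result most similar to ours is Isakov's theorem on the singularity at a first order phase transition \cite{I84}, which is also caused by large droplets.

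We want to state clearly what is not proven here. Our lower bound does not cover a single species of fermions, nor any prescribed choice of the masses, such as equal masses. Moreover, we expand in the bare charge at fixed lattice spacing, whereas Dyson phrased his argument for the renormalized series in the continuum.

We now describe the method. We continue to $g^2<0$ and expand in the inverse masses. The coefficient which has the same degree in two different masses is a variance with respect to a Gaussian measure, and this excludes cancellations. To pass to infinite volume we integrate out the hard photons exactly and treat the soft photons by Feynman graphs. These graphs are Eulerian, which allows us to estimate them with only two Ward identities per vertex. The same estimate gives the upper bound. Since the two bounds nearly match, potential theory then gives the lower bound for almost all masses. The use of potential theory to prove generic divergence is familiar from dynamical systems \cite{PM03}. To show that the series is asymptotic we use the Langevin equation, an idea which was applied to scalar fields in \cite{SZZ23}.

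\section{Model and Statement of Results}

Let $\Lambda:=(\Z/L\Z)^4$ with $L\geq3$. For $x$ in $\Lambda$ or $\Z^4$ we denote by $|x|$ the distance to the origin in the maximum norm. A bond is a pair $b=(x,\mu)$ with $\mu\in\{1,\dots,4\}$. It joins $x$ to $x+e_\mu$, and distances between bonds refer to the points $x$. For functions on bonds we write $(J,a):=\sum_bJ(b)a(b)$.

Let $\gamma_1,\dots,\gamma_4$ be Hermitian $4\times4$ matrices with entries in $\{0,\pm1,\pm i\}$ which satisfy $\gamma_\mu\gamma_{\mu'}+\gamma_{\mu'}\gamma_\mu=2\delta_{\mu\mu'}$. Then $P_\mu^\pm:=(1\pm\gamma_\mu)/2$ are orthogonal projections of rank two. For a complex function $a$ on the bonds we define the hopping operator on $\ell^2(\Lambda;\C^4)$ by
\begin{equation}\label{eq:H}
(H(a)\psi)(x):=\sum_{\mu=1}^4\left[e^{a(x,\mu)}P_\mu^-\psi(x+e_\mu)+e^{-a(x-e_\mu,\mu)}P_\mu^+\psi(x-e_\mu)\right].
\end{equation}
The Wilson--Dirac operator of a fermion with mass $m>0$ and charge $g\in\R$ in a real vector potential $A$ is $m+4-H(igA)$. Since $H(igA)$ is a sum of four unitaries, this operator is invertible. Its determinant is real by Lemma \ref{lem:currents}, and hence positive by continuity in $m$.

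Let $\Delta$ be the lattice Laplacian, acting on each component $A(\cdot,\mu)$. For $0<\sigma\leq1$ let $\mu_\sigma$ be the centered Gaussian measure with covariance $G_\sigma:=(\sigma^2-\Delta)^{-1}$. It describes the photon field in Feynman gauge, and $\sigma$ serves as an infrared cutoff. For $N_f$ species of fermions with masses $m=(m_1,\dots,m_{N_f})\in(0,\infty)^{N_f}$ the vacuum energy density is
\begin{equation}\label{eq:E}
E_{\Lambda,\sigma}(g):=-\frac1{|\Lambda|}\log\int\prod_{\nu=1}^{N_f}\det\big(m_\nu+4-H(igA)\big)\,d\mu_\sigma(A).
\end{equation}
This is an even, real analytic function of $g$. We denote its Taylor coefficients at zero by $E^{(2n)}_{\Lambda,\sigma}$. They are the usual sums of connected vacuum graphs. We set
$$
E(g):=\limsup_{\sigma\downarrow0}\,\limsup_{L\to\infty}E_{\Lambda,\sigma}(g).
$$
Everything below holds equally with $\liminf$ in place of $\limsup$. The following theorem is our main result.

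\begin{theorem}\label{thm:main}
Let $N_f\geq1$.
\begin{itemize}
\item[(i)] For all $m\in(0,\infty)^{N_f}$ and $n\geq0$ the limit $E^{(2n)}:=\lim_{\sigma\downarrow0}\lim_{L\to\infty}E^{(2n)}_{\Lambda,\sigma}$ exists. For every $m_0>0$ there is a constant $C$ such that
$$
|E^{(2n)}|\leq(C\sqrt n)^n\qquad\text{if }n\geq1\text{ and }\min_\nu m_\nu\geq m_0 .
$$
\item[(ii)] For all $m$ and $n$ we have $E(g)=\sum_{k=0}^nE^{(2k)}g^{2k}+O(g^{2n+2})$ as $g\to0$.
\item[(iii)] Let $N_f\geq2$. For Lebesgue almost every $m\in(0,\infty)^{N_f}$ there is a finite $q$ such that
$$
|E^{(2n)}|\geq\left(\frac{\sqrt n}{(\log n)^q}\right)^n\qquad\text{for infinitely many }n.
$$
\end{itemize}
\end{theorem}

An asymptotic expansion of an analytic function is its Taylor series. So the next statement is an immediate consequence.

\begin{corollary}\label{cor:main1}
Let $N_f\geq2$. For almost every $m$,
$$
\limsup_{n\to\infty}\frac{\log|E^{(2n)}|}{\log n!}=\frac12 .
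$$
In particular, $\sum_nE^{(2n)}g^{2n}$ diverges for every $g\neq0$, and $E$ is not real analytic at $g=0$.
\end{corollary}

The divergence carries over to Green's functions. Let $\langle\,\cdot\,\rangle$ denote the expectation in the probability measure defined by the integral in \eqref{eq:E}.

\begin{corollary}\label{cor:main2}
Parts (i) and (iii) of Theorem \ref{thm:main} also hold for the Taylor coefficients of
$$
\big\langle\tr\,(m_1+4-H(igA))^{-1}(0,0)\big\rangle\qquad\text{and}\qquad\sum_\mu\big\langle A(0,\mu)\,((\sigma^2-\Delta)A)(0,\mu)\big\rangle .
$$
\end{corollary}

\section{Analytic Perturbation Theory}\label{sec:ana}

In this section we treat photon propagators which are summable. We use the variables
$$
\kappa_\nu:=(m_\nu+4)^{-1},\qquad t:=-g^2,
$$
and allow them to be complex. Positive masses correspond to $0<\kappa_\nu<1/4$. We set $\DD_\rho:=\{\kappa\in\C^{N_f}\,|\,\max_\nu|\kappa_\nu|<\rho\}$ and
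\begin{equation}\label{eq:d}
d(z,a):=\det(1-zH(a))=\sum_{j\geq0}z^jd_j(a),\qquad d_j(a)=\sum_Jw_j(J)\,e^{(J,a)} .
\end{equation}
The last sum is finite and runs over integer valued functions $J$ on the bonds, which we call currents.

Let $C$ be an even summable function on $\Z^4$. It acts by convolution on each component of a function on bonds. On $\Lambda$ we use its periodization and denote it by the same symbol. We define the linear functional $\EE_{tC}$ by $\EE_{tC}\,e^{(J,a)}:=e^{t(J,CJ)/2}$, and we set
$$
Z_\Lambda(t,\kappa,h;C):=\EE_{tC}\prod_\nu d(\kappa_\nu,a+h),
$$
where $h$ is an external field. Let $f_{n,\Lambda,\sigma}(\kappa)$ be the coefficient of $t^n$ in $|\Lambda|^{-1}\log Z_\Lambda(t,\kappa,0;G_\sigma)$. Then
\begin{equation}\label{eq:Ef}
E^{(2n)}_{\Lambda,\sigma}=(-1)^{n+1}f_{n,\Lambda,\sigma}(\kappa)+4\delta_{n0}\sum_\nu\log\kappa_\nu .
\end{equation}
Throughout, $c$ denotes a finite positive constant which may change from line to line. It never depends on $L$ or $\sigma$.

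\begin{theorem}\label{thm:massive}
Let $\rho<1/4$. There are $\epsilon,\delta_0\in(0,1]$ and $c$, depending only on $\rho$ and $N_f$, with the following property. Suppose that $\sum_x|C(x)|e^{\delta|x|}\leq\theta$ for some $\delta\in[0,\delta_0]$. Then for $\kappa\in\DD_\rho$, $|t|<\epsilon^2/\theta$, and $\|h\|_\infty<\epsilon$,
$$
\log Z_\Lambda(t,\kappa,h;C)=\sum_\nu\log d(\kappa_\nu,0)+\sum_YU_Y(t,\kappa,h).
$$
Here $Y$ runs over nonempty sets of bonds, $U_Y$ is analytic and depends on $h$ only through $h|_Y$, and for every bond $b$
\begin{equation}\label{eq:U}
\sum_{Y\ni b}e^{\delta\diam Y}\sup|U_Y|\leq c .
\end{equation}
In particular $|\Lambda|^{-1}|\log Z_\Lambda|\leq c$, and $|f_{n,\Lambda,\sigma}|\leq c\,(\epsilon\sigma)^{-2n}$ on $\DD_\rho$.
\end{theorem}

\begin{proof}
The operator $H(a)-H(0)$ is a sum of terms $(e^{a_i}-1)|u_i\rangle\langle v_i|$, two for each bond and orientation. Here $a_i=\pm a(b_i)$, and $u_i,v_i$ are unit vectors supported at the ends of the bond $b_i=(x_i,\mu_i)$. We include the species $\nu_i$ in the index $i$ and set
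$$
K_{ij}:=-\delta_{\nu_i\nu_j}\kappa_{\nu_i}\langle v_i,(1-\kappa_{\nu_i}H(0))^{-1}u_j\rangle .
$$
The Neumann series gives $|K_{ij}|\leq c(4\rho)^{|x_i-x_j|}$. Expanding in principal minors we find
$$
\frac{Z_\Lambda}{\prod_\nu d(\kappa_\nu,0)}=\sum_X\Theta_X,\qquad\Theta_X:=\det(K_{ij})_{i,j\in X}\ \EE_{tC}\prod_{i\in X}(e^{a_i+h_i}-1).
$$
With the covariances $M_{ij}=\pm t\,\delta_{\mu_i\mu_j}C(x_i-x_j)$, the last expectation equals
\begin{equation}\label{eq:diff}
\int_{[0,1]^X}\Big(\prod_{i\in X}\partial_{y_i}\Big)\exp\Big(\sum_iy_ih_i+\frac12\sum_{i,j}y_iy_jM_{ij}\Big)dy .
\end{equation}
For $i\neq j$ we multiply $K_{ij}$ and $M_{ij}$ by a parameter $s_{ij}=s_{ji}$. The resulting function $\Theta_X(s)$ factorizes whenever $s$ vanishes between the blocks of a partition of $X$. By the forest formula, Theorem \ref{thm:forest}, $\sum_X\Theta_X$ is therefore the partition function of a gas of disjoint sets with activities
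$$
\zeta(X)=\sum_{T\text{ tree on }X}\int_{[0,1]^T}\Big(\prod_{ij\in T}\partial_{s_{ij}}\Big)\Theta_X(s^T(w))\,dw .
$$

Let $n=|X|$ and $q_{ij}:=|K_{ij}|+|K_{ji}|+|C(x_i-x_j)|/\theta$. We estimate the derivative in $s_{ij}$ by Cauchy's formula on a circle of radius $1/q_{ij}$. (It vanishes if $q_{ij}=0$.) On these $n-1$ circles we have $\sum_{i,j}|s_{ij}K_{ij}|\leq cn$ and $\sum_{i,j}|s_{ij}M_{ij}|\leq c\epsilon^2n$, where $s_{ii}=1$. The determinant is bounded by the product of the $\ell^1$ norms of its rows, and hence by $c^n$. Cauchy's formula in the variables $y_i$, with radius $1/\epsilon$, bounds \eqref{eq:diff} by $(c\epsilon)^n$. Thus
$$
\sup|\zeta(X)|\leq(c\epsilon)^n\sum_T\prod_{ij\in T}q_{ij}.
$$
Choose $\delta_0$ with $4\rho e^{\delta_0}<1$. Then $\sum_jq_{ij}e^{\delta|x_i-x_j|}\leq c$. By Cayley's formula, for small $\epsilon$,
$$
\sum_{X\ni i}e^{|X|+\delta\diam X}\sup|\zeta(X)|\leq\sum_{n\geq1}(c\epsilon)^n\frac{n^{n-2}}{(n-1)!}\leq1 .
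$$
We apply Theorem \ref{thm:polymer} with $\bar\zeta(X)=e^{\delta\diam X}\sup|\zeta(X)|$, and let $U_Y$ be the sum of the terms whose bonds make up $Y$. This gives \eqref{eq:U}. The last claim follows from Cauchy's estimate, since $\sum_x|G_\sigma(x)|=\sigma^{-2}$.
\end{proof}

\section{Outline of the Proof}

By the Pauli principle a bond carries at most two units of current of each species. A current made of $j$ hops therefore has energy $(J,G_0J)$ at most of order $j^{3/2}$, and this order is attained by a coil of diameter $j^{1/4}$. If there were no cancellations, the coefficient of $t^n$ would be of size $\sum_j\kappa^jj^{3n/2}/n!$, which is roughly $c^n\sqrt{n!}$. The facts about currents are collected in Section \ref{sec:sym}.

In Section \ref{sec:soft} we split the propagator into a hard part of finite range and a soft part, which carries the momenta below $N^{-1/2}$. We then estimate graphs of soft photons. The choice $N\approx\sqrt n$ gives the upper bound in order $n$.

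In Section \ref{sec:lower} we take $t>0$ and keep only the degrees up to a large number $\ell$ in $\kappa_1$ and $\kappa_2$. To these degrees the hard photon theory can be computed exactly on a torus whose size is a power of $\ell$. For a suitable $t$ of order $\ell^{-1/2}\log\ell$ and a suitable $j$, the coefficient of $\kappa_1^j\kappa_2^j$ in $\log Z_\Lambda$ is essentially the variance of $d_j$. The coil makes this variance large. The main difficulty is to show that the soft photons cannot cancel it, see Lemma \ref{lem:shift}.

Section \ref{sec:asy} shows that the expansion is asymptotic, and Section \ref{sec:main} completes the proofs. Two standard expansion formulas are stated in Appendix A, and a lemma from potential theory is proven in Appendix B.

\section{Symmetries and Currents}\label{sec:sym}

\begin{lemma}\label{lem:currents}
We have $d_0=1$, $d_1=0$, and the following.
\begin{itemize}
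\item[(a)] If $w_j(J)\neq0$, then $\|J\|_1\leq j$ and $\|J\|_\infty\leq2$.
\item[(b)] $\sum_J|w_j(J)|\leq(128|\Lambda|)^j$.
\item[(c)] $2^jw_j(J)\in\Z$ and $w_j(-J)=w_j(J)$.
\end{itemize}
\end{lemma}

\begin{proof}
Up to sign, $d_j$ is the sum of the principal minors of $H(a)$ of order $j$. The matrix $H(a)$ has zero diagonal and at most $128|\Lambda|$ nonzero entries. Each entry is $e^{\pm a(b)}$ times an element of $\frac12\Z[i]$ of modulus at most one. Moreover, $e^{a(b)}$ and $e^{-a(b)}$ each multiply an operator of rank two. This proves (a), (b), and $2^jw_j(J)\in\Z[i]$.

The Clifford algebra in four dimensions has only one irreducible representation. So the families $(\overline{\gamma_\mu})$ and $(-\gamma_\mu^T)$ are both similar to $(\gamma_\mu)$. The first fact shows that $\overline{H(a)}$ is similar to $H(a)$ for real $a$, and hence $w_j$ is real. The second shows that $H(a)^T$ is similar to $H(-a)$, and hence $w_j$ is even.
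\end{proof}

\begin{lemma}\label{lem:coil}
Let $R\in\N$ and $L>4R$. There are $j\leq8R^4$ and a current $J$ supported in $[-R,R]^4$ such that $w_j(J)\neq0$ and, on $\Z^4$, $(J,G_0J)\geq R^6/c$.
\end{lemma}

\begin{proof}
For $k,x_3,x_4\in\{1,\dots,R\}$ take the boundary of the square $[-k,k]^2\times\{(x_3,x_4)\}$, oriented counterclockwise. Let $J$ be the sum of these $R^3$ disjoint loops, and let $j:=\|J\|_1=4R^3(R+1)$. A product of $j$ entries of $H(a)$ with total current $J$ uses each hop of each loop exactly once. Hence $w_j(J)$ is a product over the loops, and each loop contributes
$$
-\tr(P_1^-P_2^-P_1^+P_2^+)=\tfrac12 .
$$
Let $\chi$ be equal to $1$ on $[-R,R]^4$, vanish outside $[-2R,2R]^4$, and have Lipschitz constant $1/R$. Set $\varphi(x,\mu):=\delta_{\mu2}x_1\chi(x)$. Then $(J,\varphi)$ is the total area of the squares, so that $(J,\varphi)\geq R^5$. Also $(\varphi,-\Delta\varphi)\leq cR^4$. The claim follows from $(J,\varphi)^2\leq(J,G_0J)(\varphi,-\Delta\varphi)$.
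\end{proof}

\section{Soft Photons and the Upper Bound}\label{sec:soft}

Let $0\leq\sigma\leq1$ and $N\in\N$. The operator $Q:=(16+\Delta)/(16+\sigma^2)$ has a nonnegative kernel and a nonnegative Fourier transform. For $\sigma=0$ it is the transition matrix of a lazy random walk. We write
\begin{equation}\label{eq:split}
G_\sigma=C_N+S_N,\qquad C_N:=\frac1{16+\sigma^2}\sum_{k=0}^{N-1}Q^k,\qquad S_N:=Q^NG_\sigma .
\end{equation}
Both kernels are nonnegative, and $C_N(x)=0$ for $|x|\geq N$. The exponential moments of the random walk give
\begin{equation}\label{eq:C}
\sum_xC_N(x)e^{|x|/\sqrt N}\leq cN .
\end{equation}
For momenta, $|p|$ denotes the $\ell^1$ norm. Real momenta are represented in $[-\pi,\pi]^4$, and $dp$ is the normalized Lebesgue measure. The Fourier transform $\hat S_N$ increases as $\sigma\downarrow0$, and $0\leq\hat S_N(p)\leq c|p|^{-2}e^{-N|p|^2/c}$. Thus
\begin{equation}\label{eq:S}
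|p|^2\hat S_N(p)\leq c,\qquad\sup_xS_N(x)\leq\int\hat S_N(p)\,dp\leq c/N .
\end{equation}

\begin{lemma}\label{lem:energy}
Let $L>2N$. If $J$ is a current on $\Lambda$ with $\|J\|_\infty\leq2$ and $\|J\|_1\leq j\leq N^2$, then $(J,C_NJ)\leq cj^{3/2}$.
\end{lemma}

\begin{proof}
Let $N':=\lceil\sqrt j\rceil$. Then $(J,C_{N'}J)\leq N'\|J\|_2^2\leq2N'j$. The kernel of $C_N-C_{N'}$ lies between $0$ and $c/N'$ by \eqref{eq:S}, so it contributes at most $cj^2/N'$.
\end{proof}

Next we define the vertices which result from integrating out the hard photons. For the moment all expressions are formal power series in $\kappa$. Expanding ${\rm Tr}\log(1-zH(a))$ gives
$$
\log d(z,a)=\sum_\omega c_\omega z^{|\omega|}e^{(J_\omega,a)},
$$
where $\omega$ runs over closed nearest neighbor paths with a starting point, $|\omega|\geq2$ is the length, and $J_\omega$ is the current. Mayer's expansion yields
$$
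\log Z_\Lambda(t,\kappa,h;C_N)=\sum_{\uo}v(\uo)\,e^{(J_{\uo},h)} .
$$
Here $\uo=(\omega_1,\dots,\omega_s)$ runs over finite sequences of paths, $J_{\uo}:=\sum_iJ_{\omega_i}$, and
$$
v(\uo):=\frac1{s!}\prod_{i=1}^s\Big[c_{\omega_i}e^{t(J_{\omega_i},C_NJ_{\omega_i})/2}\sum_\nu\kappa_\nu^{|\omega_i|}\Big]\sum_\Gamma\prod_{ik\in\Gamma}\Big(e^{t(J_{\omega_i},C_NJ_{\omega_k})}-1\Big),
$$
where $\Gamma$ runs over the connected graphs on $\{1,\dots,s\}$. If $v(\uo)\neq0$ has degree $j$ in $\kappa$, then the union of the paths has diameter at most $jN$. For $j\leq L/(4N)$ these terms are thus the same on $\Lambda$ as on $\Z^4$.

Let $\hat J(p)_\mu:=\sum_xJ(x,\mu)e^{ip\cdot x}$. For $k\geq0$ and complex momenta with $p_1+\dots+p_k=0$ modulo $2\pi$, we define
\begin{equation}\label{eq:V}
V_k(p_1,\dots,p_k):=\sum_{[\uo]}v(\uo)\,\hat J_{\uo}(p_1)\otimes\dots\otimes\hat J_{\uo}(p_k),
\end{equation}
where the sum is over translation classes on $\Z^4$. A coefficient of $V_k$ of degree $j$ in $\kappa$ is a finite sum. It is entire in $t$ and continuous in $\sigma\in[0,1]$, and it is a trigonometric polynomial of degree at most $jN$ in each component of $p_1,\dots,p_{k-1}$.

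Let $h_i(x,\mu):=\delta_{\mu\mu_i}e^{ip_i\cdot x}$ for $x\in[-L/2,L/2)^4$, and let $1_b$ be the indicator function of the bond $b$. In all degrees $j\leq L/(4N)$ the component $(\mu_1,\dots,\mu_k)$ of $V_k$ is given by the following directional derivatives at $h=0$:
\begin{align}
V_k&=|\Lambda|^{-1}\partial_{h_1}\cdots\partial_{h_k}\log Z_\Lambda&&\text{if all }p_i\in\tfrac{2\pi}L\Z^4,\label{eq:Va}\\
V_k&=\partial_{h_1}\cdots\partial_{h_{k-1}}\partial_{1_{(0,\mu_k)}}\log Z_\Lambda&&\text{for all momenta, }k\geq1.\label{eq:Vb}
\end{align}
By Lemma \ref{lem:currents} (c), $Z_\Lambda$ is even in $h$. Hence $V_k=0$ for odd $k$, which is Furry's theorem. Since the paths are closed, $\hat J_{\uo}(0)=0$. This gives the Ward identities
\begin{equation}\label{eq:ward}
V_k=0\ \text{ if some }p_i=0,\qquad V_2(p,-p)=O(|p|^2).
\end{equation}

The sum of the connected graphs with $M$ soft lines and $u$ vertices is
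\begin{equation}\label{eq:Phi}
\Phi_{M,u}:=\frac1{u!}\sum_{\substack{k_1+\dots+k_u=2M\\k_v\geq2\text{ even}}}\frac1{k_1!\cdots k_u!}\sum_{\text{pairings}}\ \sum_{(\mu_e)}\int\prod_{e=1}^M\hat S_N(p_e)\prod_{v=1}^uV_{k_v}.
\end{equation}
The second sum runs over those pairings of the $2M$ legs which give a connected graph. The two legs of a line $e$ carry the index $\mu_e$ and the momenta $\pm p_e$. The integral is with respect to the normalized Haar measure on the group of real momenta conserved at every vertex. For any spanning tree, the momenta of the lines outside the tree are independent and uniformly distributed. We set
\begin{equation}\label{eq:W}
W_n(t):=V_0+\sum_{M=1}^n\sum_{u=1}^Mt^M\Phi_{M,u}.
\end{equation}

To estimate the graphs we fix $t$ and regard the components of the $V_k$ as elements of a commutative Banach algebra of power series in $\kappa$. We write $\|V_k\|$ for the largest norm of a component.

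\medskip
\noindent{\bf Hypothesis (V)} There are positive constants $\eta,K,\delta$ such that $\|V_k\|\leq\eta\,k!\,K^k$ for all even $k\geq2$, whenever the independent momenta $p_1,\dots,p_{k-1}$ satisfy $|{\rm Im}\,p_i|\leq\delta$ for $i\leq2$ and are real for $i>2$.

\begin{lemma}\label{lem:graphs}
Assume Hypothesis (V). Then the integrals in \eqref{eq:Phi} converge absolutely, also for $\sigma=0$, and with an absolute constant $c$,
$$
\|\Phi_{M,u}\|\leq\frac{(cK^2)^M\eta^u}{N\,\delta^{2(u-1)}}\left(\frac MN\right)^{M-u}.
$$
\end{lemma}

\begin{proof}
For real momenta we have
\begin{equation}\label{eq:twolegs}
\|V_k\|\leq\eta\,k!\,K^k\,\frac{|p_1|}\delta\,\frac{|p_2|}\delta .
\end{equation}
Indeed, for $k\geq4$ we replace $p_i$ by $z_ip_i$ for those $i\in\{1,2\}$ with $|p_i|<\delta$, let $p_k$ compensate, and apply the Schwarz lemma on the discs $|z_i|\leq\delta/|p_i|$, using \eqref{eq:ward}. For $k=2$ we use the double zero. By symmetry, \eqref{eq:twolegs} holds for any two legs.

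Fix a graph. It is connected and all degrees are even, so it has an Euler circuit which starts and ends at the vertex $1$. For $v\neq1$ let $e_1(v)$ be the line by which the circuit enters $v$ for the first time, and let $e_2(v)$ be the line by which it leaves $v$ for the last time. These lines occupy different legs of $v$. The set $T_1:=\{e_1(v)\}$ is a spanning tree, since $e_1(v)$ joins $v$ to a vertex which was visited earlier. Reversing the circuit shows that $T_2:=\{e_2(v)\}$ is a spanning tree as well.

At each $v\neq1$ we apply \eqref{eq:twolegs} to these two legs. After taking out the factor $\prod_v\eta\,k_v!\,K^{k_v}$, we are left with $\int I_1I_2$, where
$$
I_i:=\prod_e\hat S_N(p_e)^{1/2}\prod_{e\in T_i}\frac{|p_e|}\delta .
$$
In $\int I_i^2$ we use the first bound of \eqref{eq:S} on the lines of $T_i$ and integrate over the other lines. By the Cauchy--Schwarz inequality,
$$
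\int I_1I_2\leq(c/\delta^2)^{u-1}(c/N)^{M-u+1}.
$$
There are $4^M$ choices of the indices, at most $2^M$ choices of $(k_v)$, and at most $(2M)^M$ pairings. Since $1/u!\leq e^MM^{-u}$, the lemma follows.
\end{proof}

\begin{theorem}\label{thm:upper}
The limit $f_n:=\lim_{\sigma\downarrow0}\lim_{L\to\infty}f_{n,\Lambda,\sigma}$ exists locally uniformly on $\DD_{1/4}$. For every $N$ and every $n'\geq n$, it is the coefficient of $t^n$ in $W_{n'}(t)$ at $\sigma=0$. For each $\rho<1/4$ there is a $C_\rho\geq1$ such that
\begin{equation}\label{eq:upper}
\sup_{\DD_\rho}|f_n|\leq(C_\rho\sqrt n)^n,\qquad n\geq1 .
\end{equation}
\end{theorem}

\begin{proof}
In this proof $c$ may depend on $\rho$ and $N_f$. By \eqref{eq:C}, Theorem \ref{thm:massive} applies to $C_N$ with $\theta=cN$ and decay rate $\delta_0/\sqrt N$. Set $\delta:=\delta_0/(2\sqrt N)$ and take momenta as in Hypothesis (V). Only sets $Y$ which contain the bond $(0,\mu_k)$ contribute to \eqref{eq:Vb}. On such a set the product of the supremum norms of the $h_i$ is at most $e^{2\delta\diam Y}$. By Cauchy's estimate, the $k$-th derivative of $U_Y$ at $h=0$ has norm at most $(k/\epsilon)^k\sup|U_Y|$ as a multilinear form. So \eqref{eq:U} bounds the right hand side of \eqref{eq:Vb} by $c^kk!$, uniformly in $L$, $\sigma$, $\kappa\in\DD_\rho$, and $|t|\leq1/(cN)$.

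Each Taylor coefficient in $\kappa$ is independent of $L$ for large $L$. By Vitali's theorem the series $V_k$ thus converge on $\DD_\rho$ and obey the same bound. Likewise $|V_0|\leq c$, and the $V_k$ are continuous in $\sigma\in[0,1]$. Hence Hypothesis (V) holds in the algebra of bounded analytic functions on $\DD_\rho$, with $\eta=K=c$. Lemma \ref{lem:graphs} gives
\begin{equation}\label{eq:Phibound}
\sup_{\DD_\rho}|\Phi_{M,u}|\leq(cN)^M\left(M/N^2\right)^{M-u}\qquad\text{for }|t|\leq1/(cN).
\end{equation}

Let $\sigma>0$. By \eqref{eq:split}, $Z_\Lambda(t,\kappa,0;G_\sigma)$ is obtained by applying $\EE_{tS_N}$, in the variable $h$, to $Z_\Lambda(t,\kappa,h;C_N)$. We use Wick's theorem, the linked cluster theorem, and \eqref{eq:Va}. They show that in any fixed degree in $\kappa$, and for large $L$, the function $f_{n,\Lambda,\sigma}$ is the coefficient of $t^n$ in $W_{n'}$ with the integrals replaced by Riemann sums. The integrands are continuous, so the sums converge. The functions $f_{n,\Lambda,\sigma}$ are bounded uniformly in $L$ by Theorem \ref{thm:massive}. Hence they converge locally uniformly to the coefficient of $t^n$ in $W_{n'}$.

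The proof of Lemma \ref{lem:graphs} provides an integrable majorant which does not depend on $\sigma$. So the limit $\sigma\downarrow0$ exists by dominated convergence and Vitali's theorem.

Finally, choose $N=\lceil\sqrt n\rceil$. Then $M\leq N^2$ in $W_n$, and \eqref{eq:Phibound} shows that $|W_n(t)|\leq c$ for $|t|\leq1/(cN)$, after increasing $c$. Cauchy's estimate gives \eqref{eq:upper}.
\end{proof}

\section{Imaginary Charge and the Lower Bound}\label{sec:lower}

In this section we prove the following theorem.

\begin{theorem}\label{thm:lower}
Let $N_f\geq2$. There is a constant $c$ such that, for infinitely many $n$, both $\sup_{\DD_{1/8}}|f_n|$ and $\sup_{\DD_{1/8}}|\partial_{\kappa_1}f_n|$ are at least
$$
\left(\frac{\sqrt n}{c\,(\log n)^{3/2}}\right)^n .
$$
\end{theorem}

We set $\sigma=0$ and $\kappa_\nu=0$ for $\nu\geq3$. For a large integer $\ell$ we define
$$
N:=\ell^{15},\qquad L:=16\ell N,\qquad\lambda:=\beta\log\ell,\qquad r:=e^{-\lambda}.
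$$
The number $\beta\geq1500$ will be fixed in the proof of Lemma \ref{lem:shift}, and until then constants do not depend on $\beta$. No constant depends on $\ell$, and all statements are meant for $\ell$ sufficiently large. Note that $128|\Lambda|\leq\ell^{65}$ and $\ell^{150}\leq r^{-1/10}$.

We write $C:=C_N$ and let $1/\ell\leq t\leq1$. Since $C\geq1/16$ as an operator, $\EE:=\EE_{tC}$ is the expectation in a Gaussian probability measure on real fields $a$. We denote its $L^2$ norm by $\|\cdot\|_t$. The $L^q$ norm of $e^{(J,a)}$ is $e^{qt(J,CJ)/2}$. Hence Lemmas \ref{lem:currents} and \ref{lem:energy} imply
\begin{equation}\label{eq:abs}
\|d_j\|_t\leq\ell^{65j}e^{ctj^{3/2}},\qquad j\leq\ell .
\end{equation}
Let $\mathcal P$ be the space of functions $F(a)=\sum_Jw(J)e^{(J,a)}$ with complex coefficients, where $J$ runs over the currents with $\|J\|_\infty\leq2$ and $\|J\|_1\leq\ell$. We set $[F]:=\sum_J|w(J)|$ and $\partial_b:=\partial/\partial a(b)$.

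\begin{lemma}\label{lem:bernstein}
For $F\in\mathcal P$,
$$
\Big(\sum_b\|\partial_bF\|_t^2\Big)^{1/2}\leq4\ell^2\|F\|_t+e^{-\ell^3/4}[F].
$$
\end{lemma}

\begin{proof}
Let $F=\sum_kF_k$ be the decomposition into Hermite polynomials of degree $k$. Then
$$
\sum_kk\|F_k\|_t^2=t\,\EE(\overline{\partial F},C\partial F)\geq\frac1{16\ell}\sum_b\|\partial_bF\|_t^2 .
$$
For $F=e^{(J,a)}$ we have $\|F_k\|_t^2=e^vv^k/k!$ with $v=t(J,CJ)\leq c\ell^{3/2}$. By the triangle inequality, $\sum_k4^k\|F_k\|_t^2\leq e^{c\ell^{3/2}}[F]^2$ for all $F\in\mathcal P$. The terms with $k>\ell^3$ thus contribute at most $2^{-\ell^3}e^{c\ell^{3/2}}[F]^2$ to $\sum_kk\|F_k\|_t^2$. The other terms contribute at most $\ell^3\|F\|_t^2$.
\end{proof}

The next lemma limits the cancellations in the $L^2$ norm of $d_j$.

\begin{lemma}\label{lem:nocancel}
If $1\leq j\leq\ell$ and $w_j(J)\neq0$, then $e^{t(J,CJ)}\leq\ell^{150j}(1+\|d_j\|_t)$.
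\end{lemma}

\begin{proof}
We equip $\mathcal P$ with the norm $\|F\|_t+e^{-\ell^3/4}[F]$. By Lemma \ref{lem:bernstein} and $[\partial_bF]\leq2[F]$, the operator $\partial_b$ has norm at most $4\ell^2$. On the exponentials $e^{(J',a)}$ which occur in $d_j$, the operator $\partial_b$ has eigenvalues in $\{-2,\dots,2\}$, and $\sum_b\partial_b^2$ has the eigenvalues $\|J'\|_2^2\in\{0,\dots,2j\}$.

We use Lagrange interpolation polynomials in these operators. First we project onto $J'(b)=J(b)$ for each of the at most $j$ bonds in the support of $J$. Each of these polynomials has norm at most $(4\ell^2+2)^4\leq\ell^9$. Then we project onto $\|J'\|_2^2=\|J\|_2^2$, by a polynomial of norm at most $(64|\Lambda|\ell^4+2\ell)^{2j}\leq\ell^{138j}$. Only $J'=J$ survives. Therefore
$$
|w_j(J)|\,e^{t(J,CJ)}\leq\ell^{147j}(\|d_j\|_t+1).
$$
It remains to note that $|w_j(J)|\geq2^{-j}$ by Lemma \ref{lem:currents} (c).
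\end{proof}

\begin{lemma}\label{lem:choice}
There are $t$ and $j$ with $\lambda/c\leq t\sqrt\ell\leq c\lambda$ and $\ell/c\leq j\leq\ell$ such that
$$
\max_{1\leq i\leq\ell}r^i\|d_i\|_t=r^j\|d_j\|_t=r,\qquad|\EE\,d_j|\leq\tfrac12\|d_j\|_t .
$$
\end{lemma}

\begin{proof}
By \eqref{eq:abs},
\begin{equation}\label{eq:ri}
r^i\|d_i\|_t\leq\exp\big(-i\,(0.9\lambda-ct\sqrt i)\big).
\end{equation}
Recall that $d_1=0$. So the maximum is less than $r$ if $t\sqrt\ell/\lambda$ is a sufficiently small constant.

Now take the current $J$ of Lemma \ref{lem:coil} with $R=\lfloor(\ell/8)^{1/4}\rfloor$, and let $i\leq\ell$ be its degree. By \eqref{eq:S} we have $(J,CJ)\geq(J,G_0J)-c\ell^2/N\geq\ell^{3/2}/c$. Lemma \ref{lem:nocancel} gives $1+\|d_i\|_t\geq\exp(t\ell^{3/2}/c-\lambda\ell/10)$. So the maximum exceeds $1$ if $t\sqrt\ell/\lambda$ is a sufficiently large constant.

By continuity the maximum equals $r$ at some intermediate $t$. Let it be attained at $j$. Since $j\geq2$, \eqref{eq:ri} implies $ct\sqrt j\geq0.4\lambda$, and hence $j\geq\ell/c$. Finally, Lemma \ref{lem:nocancel} yields
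$$
|\EE\,d_j|\leq\sum_J|w_j(J)|e^{t(J,CJ)/2}\leq\ell^{140j}(2\|d_j\|_t)^{1/2}\leq r^{-j/10}(2\|d_j\|_t)^{1/2}.
$$
As $\|d_j\|_t=r^{1-j}$, the last claim follows.
\end{proof}

From now on $t$ and $j$ are as in Lemma \ref{lem:choice}. We show that the bound of that lemma survives a weak external field. It is essential that the admissible size of the field, $\ell^{-6}$, is much larger than the size $N^{-1/2}$ of the soft photon field.

\begin{lemma}\label{lem:shift}
If $\beta$ is a sufficiently large constant, then for all complex $h$ with $\|h\|_\infty\leq\ell^{-6}$,
$$
\max_{1\leq i\leq\ell}r^i\|d_i(\cdot+h)\|_t\leq2r .
$$
\end{lemma}

\begin{proof}
Let $X<\infty$ be the supremum of the left hand side over these $h$. We will show that for all these $h$ and $1\leq i\leq\ell$,
\begin{equation}\label{eq:l1}
r^i\Big\|\sum_b|\partial_bd_i(\cdot+h)|\,\Big\|_t\leq\ell^5(X+r).
\end{equation}
Integration along the segment from $0$ to $h$ then gives $X\leq r+\ell^{-1}(X+r)$, which proves the lemma.

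Call a bond $b$ large if $|a(b)|>\lambda/4$. Let $\Omega(a)$ be the set of bonds within distance $\ell$ of a large bond. For an integer $B$, to be chosen, let $\mathcal B$ be the event that there are at least $B\ell$ large bonds. We split the sum in \eqref{eq:l1} into three parts.

\smallskip
\noindent{\it Step 1: The event $\mathcal B$.} On $\mathcal B$ there is a current $J$, with exactly $B\ell$ nonzero values, all equal to $\pm1$, such that $(J,a)>B\ell\lambda/4$. By Lemma \ref{lem:energy} the variance of $(J,a)$ is at most $ct(B\ell)^{3/2}\leq cB^{3/2}\lambda\ell$. There are at most $(8|\Lambda|)^{B\ell}$ such currents. Hence
$$
{\rm Prob}(\mathcal B)\leq\exp\left(\lambda\ell\,\big(65B/\beta-\sqrt B/c\big)\right).
$$
On the other hand, $\sum_b|\partial_bd_i(a+h)|\leq\ell e^\ell\sum_J|w_i(J)|e^{(J,a)}$. The $L^4$ norm of this function is at most $e^{c\lambda\ell}$. We first choose $B$ large and then fix $\beta\geq\max(1500,65B)$. By H\"older's inequality, the contribution of $\mathcal B$ to \eqref{eq:l1} is then at most $e^{-\lambda\ell}$.

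\smallskip
\noindent{\it Step 2: Bonds in $\Omega(a)$, outside $\mathcal B$.} Here $|\Omega(a)|\leq cB\ell^5$. We apply the Cauchy--Schwarz inequality to the sum over $b$, and then Lemma \ref{lem:bernstein} to $d_i(\cdot+h)\in\mathcal P$. Since $[d_i(\cdot+h)]\leq e^\ell\ell^{65\ell}$, the contribution is at most
$$
(cB\ell^5)^{1/2}\big(4\ell^2X+e^{-\ell^2}\big).
$$

\smallskip
\noindent{\it Step 3: Bonds outside $\Omega(a)$.} We use $\partial_bd=d\,\partial_b\log d$. The coefficient of $z^k$ in $\partial_b\log d(z,a+h)$ is $-{\rm Tr}(H^{k-1}\partial_bH)$, a sum over closed paths of length $k$ which start along $b$. It vanishes for $k=1$. For $k\leq\ell$ these paths contain no large bond, so it is bounded by $(8e^{1+\lambda/4})^k$. Since $\sum_{k\geq2}(8e\,r^{3/4})^k\leq cr^{3/2}$, we obtain the pointwise bound
$$
r^i|\partial_bd_i(a+h)|\leq cr^{3/2}\sum_{k=0}^\ell r^k|d_k(a+h)| .
$$
The contribution of these bonds is thus at most $c|\Lambda|r^{3/2}(1+\ell X)\leq r+X$.

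Adding the three contributions proves \eqref{eq:l1}.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:lower}.}
We work in the algebra $\C[\kappa_1,\kappa_2]/(\kappa_1^{\ell+1},\kappa_2^{\ell+1})$, with the submultiplicative norm
$$
\Big\|\sum_{i,k\leq\ell}c_{ik}\kappa_1^i\kappa_2^k\Big\|:=\sum_{i,k\leq\ell}|c_{ik}|r^{i+k}.
$$
The mixed part of an element consists of the terms with $i,k\geq1$. All degrees are at most $2\ell\leq L/(4N)$, so \eqref{eq:Va} holds in this algebra. Let $F(z)$ be the coefficient of $\kappa_1^j\kappa_2^j$ in $W_{\ell^2}(z)$. It is an entire function of $z$. By Theorem \ref{thm:upper}, for $n\leq\ell^2$ its Taylor coefficient $F^{(n)}$ is the coefficient of $\kappa_1^j\kappa_2^j$ in $f_n$.

\smallskip
\noindent{\it Step 1: The hard photons.} Let $\|h\|_\infty\leq\ell^{-6}$. We write
$$
Z_\Lambda(t,\kappa,h;C)=\sum_{i,k}\kappa_1^i\kappa_2^k\,\EE\big[d_i(a+h)d_k(a+h)\big]=1+Z_1+Z_2+Z_{12},
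$$
where $Z_\nu$ contains the positive powers of $\kappa_\nu$ alone and $Z_{12}$ is the mixed part. By Lemma \ref{lem:shift}, $\|Z_\nu\|\leq2\ell r$ and $\|Z_{12}\|\leq(2\ell r)^2$. Thus $\|\log Z_\Lambda\|\leq c\ell r$. The mixed part of $\log Z_\Lambda$ equals $Z_{12}-Z_1Z_2$ up to an error of norm at most $c(\ell r)^3$. In particular its norm is at most $c(\ell r)^2$.

At $h=0$ the coefficient of $\kappa_1^j\kappa_2^j$ in $Z_{12}-Z_1Z_2$ is $\EE\,d_j^2-(\EE\,d_j)^2$. Since $d_j$ is real, this is at least $\frac34r^{2-2j}$ by Lemma \ref{lem:choice}. Hence the corresponding coefficient of $V_0$ has modulus at least
\begin{equation}\label{eq:mainterm}
\tfrac23\,r^{2-2j}/|\Lambda| .
\end{equation}

\smallskip
\noindent{\it Step 2: The soft photons.} By \eqref{eq:Va} and Cauchy's estimate, $\|V_k\|\leq c\ell r(k\ell^6)^k/|\Lambda|$ for momenta in $\frac{2\pi}L\Z^4$. In each of its $4(k-1)$ variables, $V_k$ is a trigonometric polynomial of degree at most $2\ell N=L/8$. By Bernstein's inequality, the supremum of such a polynomial on $\R$ is at most twice its maximum on $\frac{2\pi}L\Z$. At distance $y$ from the real axis it is larger by at most a factor $e^{Ly/8}$. Therefore Hypothesis (V) holds with
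$$
\eta=c\ell r/|\Lambda|,\qquad K=c\ell^6,\qquad\delta=8/L .
$$
The mixed parts of the $V_k$ satisfy it with $\eta':=c\ell^2r^2/|\Lambda|$ in place of $\eta$.

For $M\leq\ell^2$ we have $cK^2M/N\leq1/2$. The term $\Phi_{M,1}$ is linear in the vertices, so we may apply Lemma \ref{lem:graphs} to its mixed part. The mixed part of $\sum_{M\leq\ell^2}t^M\Phi_{M,1}$ therefore has norm at most
$$
\frac{cK^2\eta'}N\leq\frac{cr^2}{\ell|\Lambda|}.
$$
For the remaining graphs the same lemma gives
$$
\sum_{2\leq u\leq M\leq\ell^2}\|\Phi_{M,u}\|\leq\frac{cK^2\eta}N\sum_{u\geq2}(cK^2\eta L^2)^{u-1}\leq\frac{c\ell^{11}r^2L^2}{|\Lambda|^2}\leq\frac{r^2}{\ell|\Lambda|}.
$$
Comparing with \eqref{eq:mainterm} we conclude that
\begin{equation}\label{eq:Flower}
|F(t)|\geq\frac{r^{2-2j}}{2|\Lambda|}\geq e^{\lambda j}.
\end{equation}

\smallskip
\noindent{\it Step 3: A bound on a larger circle.} Let $|z|=2t$ and $\|h\|_\infty\leq\ell^{-6}$. By Lemmas \ref{lem:currents} and \ref{lem:energy}, for $i,k\leq\ell$,
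$$
\big|\EE_{zC}[d_i(a+h)d_k(a+h)]\big|\leq(e\ell^{65})^{i+k}e^{ct(i^{3/2}+k^{3/2})}\leq e^{c_1\lambda(i+k)}
$$
with a constant $c_1$. Replace $r$ by $re^{-c_1\lambda}$ in the definition of the norm. In the new norm $\|Z_\Lambda(z,\kappa,h;C)-1\|\leq3r$, and the estimates of Step 2 give $\|W_{\ell^2}(z)\|\leq1$. Hence
\begin{equation}\label{eq:Fupper}
|F(z)|\leq e^{c_2\lambda\ell}\qquad\text{for }|z|=2t,
\end{equation}
where $c_2:=2+2c_1$.

\smallskip
\noindent{\it Step 4: A large coefficient.} By \eqref{eq:Fupper} we have $|F^{(n)}|t^n\leq2^{-n}e^{c_2\lambda\ell}$. So the terms with $n>2c_2\lambda\ell$ contribute at most $1$ to $F(t)$. By \eqref{eq:Flower} there is an $n\leq2c_2\lambda\ell\leq\ell^2$ with
$$
|F^{(n)}|t^n\geq e^{\lambda j}/\ell^2\geq8^{2j}.
$$
Here $n\geq1$, since $f_0$ has no mixed part. By Cauchy's estimate in $\kappa$, both suprema in the theorem are at least $t^{-n}$.

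Comparison with \eqref{eq:upper} gives $n\geq1/(ct^2)\geq\ell/(c\lambda^2)$. Thus $n\to\infty$ as $\ell\to\infty$, and $\lambda\leq c\log n$. Finally, $\ell\geq n/(c\lambda)$ implies
$$
\frac1t\geq\frac{\sqrt\ell}{c\lambda}\geq\frac{\sqrt n}{c\,(\log n)^{3/2}} .
$$
This proves the theorem.\qed

\section{Asymptotic Expansion}\label{sec:asy}

In this section we prove Theorem \ref{thm:main} (ii). We fix the masses and set $\rho:=\max_\nu\kappa_\nu<1/4$. Constants may depend on the masses and on the order of the expansion. For real $A$,
$$
\sum_\nu\log d(\kappa_\nu,iA)=-\sum_{x\in\Lambda}\sum_{j\geq2}\frac1j\Big(\sum_\nu\kappa_\nu^j\Big){\rm Re}\,\tr H(iA)^j(x,x).
$$
Every derivative of $H(iA)$ in real directions of supremum norm one has norm at most $4$. Hence the sum of the terms with $j\geq L/2$, and each of its derivatives, is bounded by $(4\rho)^{L/2}$ times a power of $L$. We omit these terms and call the resulting energy density $\widetilde E_{\Lambda,\sigma}$. At fixed $\sigma>0$, the difference $\widetilde E_{\Lambda,\sigma}(g)-E_{\Lambda,\sigma}(g)$ and each of its Taylor coefficients tend to zero as $L\to\infty$. By Theorem \ref{thm:upper} it therefore suffices to bound the Taylor remainders of $\widetilde E_{\Lambda,\sigma}$ uniformly in $L$ and $\sigma$.

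A closed path of length $j<L/2$ does not wind around the torus. So $\tr H(iA)^j(x,x)$ does not change if $A(y,\mu)$ is replaced by $A(y,\mu)-A(x,\mu)$. We write this difference as a signed sum of at most $4j$ values of the lattice gradient $u=\nabla A$, along a path determined by $y-x$. The retained terms then take the form $\sum_x\phi(\tau_x\nabla A)$, where $\tau_x$ denotes translation. The function $\phi$ is real and smooth on the space of all fields $u:\Lambda\to\R^{16}$. Since $\sum_jj^s(4\rho)^j<\infty$ for every $s$,
\begin{equation}\label{eq:phi}
\sum_{y_1,\dots,y_k}\sup_u\left|\frac{\partial^k\phi}{\partial u(y_1)\cdots\partial u(y_k)}\right|\leq c_k,\qquad k\geq1 .
\end{equation}
By translation invariance, $-\widetilde E_{\Lambda,\sigma}'(g)$ is the expectation of $O_g(u):=\frac d{dg}\phi(gu)$, at $u=\nabla A$, in the corresponding probability measure. This measure is the unique invariant measure of the finite-dimensional Langevin equation
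$$
dA=\big[(\Delta-\sigma^2)A+g\nabla^*\Psi(g\nabla A)\big]ds+\sqrt2\,dB_s ,
$$
where $B_s$ is a Brownian motion and $\Psi$ is the gradient of $u\mapsto\sum_x\phi(\tau_xu)$.

Consider adapted random fields $u(s,x)$, $s\in\R$, which are covariant under translations of the noise in $s$ and $x$. We use the norm $\|u\|:=(\EE|u(0,0)|^2)^{1/2}$. The gradient of a stationary solution is obtained from the equation
\begin{equation}\label{eq:fix}
u=u_0+g\,\mathcal K\,\Psi(gu),\qquad\mathcal K:=\nabla(\partial_s+\sigma^2-\Delta)^{-1}\nabla^* ,
\end{equation}
where $u_0$ is the gradient of the stationary solution for $g=0$. We have $\|u_0\|\leq2$. The symbol of $\mathcal K$ has norm at most one, so $\|\mathcal K\|\leq1$. By \eqref{eq:phi}, $\Psi$ is Lipschitz in this norm. Thus the right hand side of \eqref{eq:fix} is a contraction with constant $1/2$ for $|g|\leq1/c$.

We solve \eqref{eq:fix} by a formal series $\sum_kg^ku_k$. For $k\geq1$, $u_k$ is $\mathcal K$ applied to a polynomial in the preceding terms, whose coefficients are summable by \eqref{eq:phi}. So $u_k$ is a polynomial in the noise, of a degree bounded in terms of $k$. By hypercontractivity, each $L^q$ norm of such a polynomial is bounded by a constant times its $L^2$ norm, see \cite[Theorem 5.10]{Ja97}. By induction and H\"older's inequality, all moments of the $u_k$ are bounded uniformly in $L$ and $\sigma$.

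Taylor's theorem now shows that $\sum_{k\leq n}g^ku_k$ solves \eqref{eq:fix} up to an error of norm at most $c|g|^{n+1}$. By the contraction property, $\|u-\sum_{k\leq n}g^ku_k\|\leq c|g|^{n+1}$. Moreover, \eqref{eq:phi} gives $\EE|O_g(u)-O_g(u')|\leq c\|u-u'\|(1+\|u'\|)$. Expanding $O_g$ at the partial sum, we see that $\widetilde E'_{\Lambda,\sigma}(g)$ differs from a polynomial of degree $n$ by at most $c|g|^{n+1}$, uniformly in $L$ and $\sigma$. This polynomial must be its Taylor polynomial. Integration in $g$ completes the proof.\qed

\section{Main Theorem}\label{sec:main}

\noindent{\it Proof of Theorem \ref{thm:main}.}
Part (i) follows from \eqref{eq:Ef} and Theorem \ref{thm:upper}. Part (ii) was shown in Section \ref{sec:asy}. To prove (iii), let $1/8<\rho'<\rho<1/4$ and set
$$
\tilde f_n:=f_n/(C_\rho\sqrt n)^n .
$$
Then $|\tilde f_n|\leq1$ on $\DD_\rho$. By Theorem \ref{thm:lower} there is an infinite set $\mathcal N\subset\N$ such that $\sup_{\DD_{1/8}}|\tilde f_n|>(\log n)^{-2n}$ for $n\in\mathcal N$. Lemma \ref{lem:potential} gives
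$$
\int_{[0,\rho']^{N_f}}\frac{-\log|\tilde f_n(\kappa)|}{n\log\log n}\,d\kappa\leq c,\qquad n\in\mathcal N .
$$
The integrands are nonnegative. By Fatou's lemma, their lower limit along $\mathcal N$ is finite for almost every $\kappa$. For such a $\kappa$ there is a finite $q$ with
$$
|f_n(\kappa)|\geq(C_\rho\sqrt n)^n(\log n)^{-qn}\qquad\text{for infinitely many }n .
$$
Now let $\rho'\uparrow1/4$ along a sequence. The map $m\mapsto\kappa$ is a diffeomorphism from $(0,\infty)^{N_f}$ onto $(0,1/4)^{N_f}$, so (iii) follows from \eqref{eq:Ef}.\qed

\medskip
\noindent{\it Proof of Corollary \ref{cor:main2}.}
Gaussian integration by parts shows that the second expectation equals $4-g\partial_gE_{\Lambda,\sigma}$. For it the claim is immediate. The first expectation equals $-\partial_{m_1}E_{\Lambda,\sigma}$. For $n\geq1$ its coefficients are $\pm\kappa_1^2\partial_{\kappa_1}f_{n,\Lambda,\sigma}$. The convergence in Theorem \ref{thm:upper} is locally uniform in complex $\kappa$, so the derivatives converge, and by Cauchy's estimate they obey a bound of the form \eqref{eq:upper}. Since Theorem \ref{thm:lower} covers $\partial_{\kappa_1}f_n$, the preceding proof applies to these functions as well.\qed

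\section*{Appendix A: Forest Formula and Polymer Expansion}

The first theorem is from \cite{BK87,AR95}.

\begin{theorem}\label{thm:forest}
Let $X$ be a finite set, and let $\Theta$ be a smooth function of variables $s_{ij}$ indexed by the two-element subsets of $X$. Then
$$
\Theta(1,\dots,1)=\sum_{T\text{ forest on }X}\int_{[0,1]^T}\Big(\prod_{ij\in T}\partial_{s_{ij}}\Big)\Theta(s^T(w))\,dw .
$$
Here $s^T_{ij}(w)$ is the minimum of $w$ along the path from $i$ to $j$ in $T$, and it is zero if there is no such path.
\end{theorem}

The second is the criterion of Koteck\'y and Preiss \cite{KP86}, in the form which follows from \cite[Theorem 5.4]{FV17}.

\begin{theorem}\label{thm:polymer}
For the nonempty subsets $X$ of a finite set $I$ let $|\zeta(X)|\leq\bar\zeta(X)$, where $\sum_{X\ni i}\bar\zeta(X)e^{|X|}\leq1$ for all $i\in I$. Then
$$
\sum_{\{X_1,\dots,X_k\}\text{ disjoint}}\ \prod_l\zeta(X_l)=\exp\Big(\sum_{k\geq1}\sum_{X_1,\dots,X_k}\varphi(X_1,\dots,X_k)\prod_l\zeta(X_l)\Big).
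$$
The coefficients $\varphi$ do not depend on $\zeta$, and they vanish unless the intersection graph of the $X_l$ is connected. For each $i$, the sum of $|\varphi|\prod_l\bar\zeta(X_l)$ over the sequences whose union contains $i$ is at most one.
\end{theorem}

\section*{Appendix B: An Estimate from Potential Theory}

\begin{lemma}\label{lem:potential}
Let $1/8<\rho'<\rho$. There is a constant $c$ such that for every analytic function $f$ on $\DD_\rho$ with $|f|\leq1$ and every $z\in\DD_{1/8}$,
$$
\int_{[0,\rho']^{N_f}}\log\frac1{|f(x)|}\,dx\leq c\log\frac1{|f(z)|}.
$$
\end{lemma}

\begin{proof}
We may assume that $f(z)\neq0$. Consider first one variable, and let
$$
\mathcal G(x,w):=\log\frac{|\rho^2-x\overline w|}{\rho|x-w|}
$$
be the Green function of the disc. Dividing $f$ by its Blaschke product, we find that $-\log|f|$ is the sum of $\mathcal G(\cdot,w)$ over the zeros $w$ of $f$, plus a nonnegative harmonic function. For the harmonic function the claim is Harnack's inequality. For the other terms it follows from the elementary bounds
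$$
\int_0^{\rho'}\mathcal G(x,w)\,dx\leq c\,(\rho-|w|),\qquad\mathcal G(z,w)\geq(\rho-|w|)/c ,
$$
which hold for all $|w|<\rho$ and $|z|<1/8$. In several variables we apply this inequality to one variable after the other and use Fubini's theorem.
\end{proof}

\end{document}
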